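# Exponential mixing, strong spectral gap, and the entropy gap at infinity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be any Zariski dense discrete subgroup of a rank one simple Lie group $G$. We prove that the frame flow on $\Gamma\backslash G$ is exponentially mixing for the Bowen–Margulis–Sullivan measure if and only if the entropy at infinity is smaller than the critical exponent. The analogous statement holds for Gibbs measures, and the rate is uniform over expander families of covers. We deduce that $L^2(\Gamma\backslash G)$ has a strong spectral gap if and only if the bottom of the Laplace spectrum is isolated.

## 1. Introduction

Let $\mathbb H$ be a real, complex, quaternionic or octonionic hyperbolic space, with maximal sectional curvature $-1$ and volume entropy $D$. Put $G=\mathrm{Isom}(\mathbb H)^\circ$, $K=\mathrm{Stab}(o)$ and $|g|=d(o,go)$. Write $T^1\mathbb H=G/M$. Right translation by $A=\{a_t\}$ is the geodesic flow on $G/M$ and the frame flow on $G$.

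Throughout, $\Gamma<G$ is discrete and Zariski dense, with limit set $\Lambda$ and critical exponent $\delta$. It need not be finitely generated.

### Previous results

The known general theorems on exponential mixing of the Bowen–Margulis–Sullivan (BMS) measure assume that $\Gamma$ is geometrically finite.

* **Geodesic flow.** Naud [Na] and Stoyanov [St] treated convex cocompact groups, following Dolgopyat [Do]. Cusps were treated by Mohammadi–Oh [MO] and Edwards–Oh [EO] for large $\delta$, by Li–Pan [LP] in $\mathrm{SO}(n,1)$, and by Khalil [Kh] in all rank one groups.
* **Frame flow.** Sarkar–Winter [SW] and Chow–Sarkar [CS] treated convex cocompact groups. Li–Pan–Sarkar [LPS] allowed cusps in $\mathrm{SO}(n,1)$.
* **Covers.** Extending Oh–Winter [OW], Sarkar [Sa] obtained a uniform rate for congruence covers in $\mathrm{SO}(n,1)$, with a constant polynomial in the level.
* **Strong spectral gap.** Kelmer–Khalil–Sarkar [KKS] proved it for geometrically finite $\Gamma<\mathrm{SO}(n,1)$ with $\delta>D/2$, as conjectured in [MO].

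Schapira–Tapie [ST] introduced the much larger class of groups with an entropy gap at infinity. For these groups the BMS measure is finite and exponentially recurrent [ST, GST], and mixing [Wi]. To my knowledge, no rate of mixing was known for this class.

### New results

Let $\Psi$ be a bounded Hölder $\Gamma$-invariant function on $T^1\mathbb H$, and put $p(\gamma)=\exp\int_o^{\gamma o}\Psi$. Subtract the pressure from $\Psi$, so that $\sum p(\gamma)e^{-s|\gamma|}$ has abscissa of convergence $0$. Let $m$ be the Gibbs measure of $\Psi$ [PPS], lifted $M$-invariantly to $\Gamma\backslash G$, and of mass one if it is finite. The main case is $\Psi=-\delta$, where $m$ is the BMS measure.

Let $\Gamma_R$ be the set of $\gamma$ such that some geodesic segment from $\bar B(o,R)$ to $\bar B(\gamma o,R)$ meets $\Gamma\bar B(o,R)$ only in these two balls. Following [ST, GST], $(\Gamma,\Psi)$ is *strongly positively recurrent* (SPR) if for every large $R$ there is $\eta>0$ with
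$$\sum_{\gamma\in\Gamma_R}p(\gamma)e^{\eta|\gamma|}<\infty .$$
For $\Psi=-\delta$ this is the entropy gap at infinity, $\delta_\infty<\delta$. That gap holds for all geometrically finite groups and for many geometrically infinite ones [ST].

Let $\|\cdot\|_\alpha$ be the sup norm plus the $\alpha$-Hölder seminorm, for a left-invariant Riemannian metric.

**Theorem A.** *The following are equivalent.*

1. *$(\Gamma,\Psi)$ is SPR.*
2. *$m$ is finite, and for each $\alpha\in(0,1]$ there are $C,\eta>0$ such that, for all functions $f,h$ on $\Gamma\backslash G$ and $t\ge0$,*
$$\Big|\int f(ga_t)h(g)\,dm-m(f)m(h)\Big|\le Ce^{-\eta t}\|f\|_\alpha\|h\|_\alpha .\tag{1.1}$$
3. *$m$ is finite, and for some $q$ and $\eta>0$, (1.1) holds with $C^q$ norms for $M$-invariant functions supported in any given compact set, with $C$ depending on that set.*

For $\Sigma\subset\Gamma$ finite and $\kappa>0$, say that a unitary representation $(\rho,\mathcal H_\rho)$ of $\Gamma$ *has gap* $(\Sigma,\kappa)$ if $\max_{\gamma\in\Sigma}|\rho(\gamma)v-v|\ge\kappa|v|$ for all $v$.

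**Theorem B.** *Assume SPR. Given $\alpha,\Sigma,\kappa$, there are $C,\eta>0$ such that, for every $\rho$ with gap $(\Sigma,\kappa)$ and all $\rho$-equivariant $f,h:G\to\mathcal H_\rho$,*
$$\Big|\int\langle f(ga_t),h(g)\rangle\,dm\Big|\le Ce^{-\eta t}\|f\|_\alpha\|h\|_\alpha\qquad(t\ge0).$$
*If $h$ has mean zero on every $M$-orbit, this holds for every unitary $\rho$, with constants independent of $\rho$.*

Taking $\rho=\ell^2_0(\Gamma'\backslash\Gamma)$ shows that (1.1) holds with the same $C$ and $\eta$ on all covers $\Gamma'\backslash G$ in an expander family. This applies in particular to the congruence expanders of [SV].

For $s>D/2$, let $\Xi_s$ be the spherical function with Laplace eigenvalue $s(D-s)$, so that $\Xi_s(g)\asymp e^{-(D-s)|g|}$. A unitary representation $\pi$ of $G$ *has exponent $\le s$* if
$$\|P_1\pi(g)P_2\|\le(d_1d_2)^2\,\Xi_s(g)$$
whenever $P_i$ is the isotypic projection of a $K$-type of dimension $d_i$. This bound passes to weakly contained representations.

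**Theorem C.** *The following are equivalent.*

1. *The bottom of the Laplace spectrum on $L^2(\Gamma\backslash\mathbb H)$ is isolated.*
2. *$\delta>\max(D/2,\delta_\infty)$.*
3. *(Strong spectral gap.) $\delta>D/2$ and $L^2(\Gamma\backslash G)=\pi_\delta\oplus\pi'$, where $\pi_\delta$ is irreducible with spherical function $\Xi_\delta$, and $\pi'$ has exponent $\le s$ for some $s<\delta$.*

*In this case, for each $(\Sigma,\kappa)$ there is $s<\delta$ such that $\mathrm{Ind}_\Gamma^G\rho$ has exponent $\le s$ for all $\rho$ with gap $(\Sigma,\kappa)$.*

In $\mathrm{SO}(n,1)$, exponent $\le s$ excludes all quasi-complementary series with parameter greater than $s$ [KKS, §§3–4]. So Theorem C contains the main theorem of [KKS].

**Corollary D.** *If $\delta_\infty<\delta$, then $\#\{\gamma:|\gamma|\le r\}=ce^{\delta r}+O(e^{(\delta-\eta)r})$ for some $c,\eta>0$.*

Beyond geometrically infinite groups, Theorem A also settles the case of frame flows with cusps outside real hyperbolic space. Our rates are not explicit, and we do not treat variable curvature.

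### Method

We use no earlier exponential mixing theorem. We realize the flow as a factor of a suspension over *independent* random elements of $\Gamma$ with an exponential moment. We then prove a twisted renewal theorem for this random walk.

The greedy construction in §3 goes back to Connell–Muchnik [CM]; see also [LNP]. The new point there is that SPR gives an exponential moment. Section 4 is a version of Dolgopyat's method that needs no doubling property of the measure. That locally constant twists do not affect this method was observed in [OW]. For the passage from spectral bounds to renewal theorems, compare [Li, ARW].

Constants $C,c,\eta>0$ may change from line to line.

## 2. Preliminaries

### Gibbs measures

Let $O_R(\gamma)$ be the set of $\xi\in\partial\mathbb H$ such that $[o,\xi)$ meets $\bar B(\gamma o,R)$. Put $\Gamma(k)=\{\gamma:k\le|\gamma|<k+1\}$, and let $d_o$ be the visual metric on $\partial\mathbb H$. We use the following standard facts; see [PPS, Chapters 2, 3, 5].

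**(G1)** Smooth functions are $d_o$-Lipschitz, and $g\in G$ is $e^{|g|}$-Lipschitz. The shadows $O_R(\gamma)$, $\gamma\in\Gamma(k)$, have diameter at most $C_Re^{-k}$ and overlap with multiplicity at most $C_R$.

**(G2)** The Patterson probability measure $\nu$ has support $\Lambda$. The continuous densities $j_\gamma=p(\gamma)\,d\gamma_*\nu/d\nu$ have bounded distortion: for some $a\in(0,1]$,
$$j_\gamma(\xi)\asymp_R1,\qquad |j_\gamma(\xi)-j_\gamma(\xi')|\le C_R\big(e^{|\gamma|}d_o(\xi,\xi')\big)^a\qquad(\xi,\xi'\in O_R(\gamma)).$$
For large $R$ we have $\nu(O_R(\gamma))\asymp_R p(\gamma)$, hence $\sum_{\Gamma(k)}p(\gamma)\le C$. Also $p(\gamma h)\asymp_R p(\gamma)p(h)$ when $\gamma o$ is within $R$ of $[o,\gamma ho]$.

**(G3)** Take Hopf coordinates $(\xi^-,\xi^+,u)$ on $T^1\mathbb H$ in which varying $\xi^-$ moves along a strong stable leaf. Then $dm=J(\xi^-,\xi^+)\,d\nu^-(\xi^-)\,d\nu(\xi^+)\,du$, where $\nu^-$ has support $\Lambda$ and $J$ is positive and locally Hölder. If $m$ is finite, the geodesic flow is ergodic.

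**(G4)** [GST, Theorems 1.4 and 1.6] SPR implies that $m$ is finite. Conversely, suppose $m$ is finite, and take a compact subset of $\Gamma\backslash\mathbb H$ whose interior meets a closed geodesic. If the vectors avoiding it during $[0,t]$ have measure $O(e^{-ct})$, then SPR holds.

### Bruhat coordinates

Write $\mathfrak g=\bigoplus_{|j|\le2}\mathfrak g_j$, where $\mathrm{Ad}(a_t)=e^{-jt}$ on $\mathfrak g_j$. Put
$$N=\exp(\mathfrak g_1+\mathfrak g_2),\qquad \bar N=\exp(\mathfrak g_{-1}+\mathfrak g_{-2}),\qquad L=AM.$$
Identify $N$ and $\bar N$ with their Lie algebras, with $M$-invariant Euclidean norms. The group $M$ is connected. Give $L=A\times M$ a bi-invariant product metric and the Haar measure $dl$, the product of $dt$ and Haar probability on $M$.

We have
$$\mathrm{span}[\mathfrak g_{-1},\mathfrak g_1]=\mathfrak g_0=\mathrm{Lie}(L).\tag{2.1}$$
Indeed, an element of $\mathfrak g_0$ that is Killing-orthogonal to the left side centralizes $\mathfrak g_{\pm1}$, and these generate $\mathfrak g$.

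Put $g^\pm=\lim_{t\to\infty}ga_{\pm t}o$. After conjugating $\Gamma$, assume $e^\pm\in\Lambda$. If $g^+\ne e^-$, write
$$g=n(g)\,\ell(g)\,\bar n(g)\in NL\bar N,\qquad \ell(g)\in a_{\lambda(g)}M .$$
Then $g^+=n(g)^+$ and $(g^{-1})^-=(\bar n(g)^{-1})^-$. If $\bar n(g)n(h)=n'l'\bar n'$, then
$$n(gh)=n(g)\,\ell(g)n'\ell(g)^{-1},\quad \ell(gh)=\ell(g)l'\ell(h),\quad \bar n(gh)=\ell(h)^{-1}\bar n'\ell(h)\,\bar n(h).\tag{2.2}$$

**Lemma 2.1.** *Suppose $g_io\to x^+$ and $g_i^{-1}o\to(y^{-1})^-$, with $x\in N$ and $y\in\bar N$. Then $n(g_i)\to x$, $\bar n(g_i)\to y$ and $\lambda(g_i)\to+\infty$.*

*Proof.* North–south dynamics gives $g_i^+\to x^+$ and $(g_i^{-1})^-\to(y^{-1})^-$. Hence $|\lambda(g_i)|\to\infty$. The sign is positive because $x^+\ne e^-$. ∎

Let $U\subset N$, $U'\subset\bar N$ be the open balls of radius $\varepsilon$ about $e$, and $B,B'$ the closed balls of radius $2\varepsilon$. Fix $\varepsilon$ so small that for $x\in B$ and $y\in B'$ we have $yx\in NL\bar N$ and $|\lambda(yx)|\le1$, and $x\mapsto\ell(yx)$ is $\frac14$-Lipschitz. For a large constant $\lambda_*\ge2$, define the alphabet
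$$\mathcal S=\{\gamma\in\Gamma:\ \gamma B^+\subset U^+,\ \bar n(\gamma)\in U',\ \lambda(\gamma)\ge\lambda_*\}.$$

We use the same symbol for a word in $\mathcal S$ and its product. By (2.2) and induction, every word $w$ has $n(w)\in B$ and $\bar n(w)\in B'$. Words act on $B$ by $w\cdot x=n(wx)$, which is the boundary action in the chart $x\mapsto x^+$. Each letter is $\frac14$-Lipschitz, $w$ is $Ce^{-\lambda(w)}$-Lipschitz, and
$$|\lambda(ww')-\lambda(w)-\lambda(w')|\le1 .\tag{2.3}$$
In particular, each added letter increases $\lambda$ by at least $1$.

For $\gamma\in\mathcal S$ and $x\in B$, the point $\gamma o$ is at bounded distance from $(\gamma\cdot x)a_{\lambda(\gamma)}o$. So $|\gamma|=\lambda(\gamma)+O(1)$, and $\gamma B^+\subset O_R(\gamma)$ for a fixed large $R$.

**Lemma 2.2.** *Put $\Lambda^+=\{x\in U:x^+\in\Lambda\}$ and $\Lambda^-=\{y\in U':(y^{-1})^-\in\Lambda\}$.*

1. *$\Lambda^+$ and $\Lambda^-$ are Zariski dense in $N$ and $\bar N$.*
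2. *Each $y\in\Lambda^-$ is a limit of points $\bar n(\gamma_i)$ with $\gamma_i\in\mathcal S$ and $\lambda(\gamma_i)\to\infty$.*
3. *$\mathcal S$ generates $\Gamma$ as a group.*
4. *There is a finite $\mathcal G\subset\Gamma$ such that, for $R$ large and all but finitely many $\gamma\in\Gamma$ with $O_R(\gamma)\subset U^+$, some $h\in\gamma\mathcal G\cap\mathcal S$ satisfies $hB^+\subset O_R(\gamma)$.*

*Proof.* (1) The set $\Lambda$ is Zariski dense in the irreducible variety $\partial\mathbb H$. By minimality, finitely many translates of any nonempty open piece of $\Lambda$ cover it.

(2) Every pair of limit points is a limit of pairs $(\gamma_io,\gamma_i^{-1}o)$. Apply Lemma 2.1 with $x=e$.

(3) Given $g\in\Gamma$, choose loxodromic $g_1,g_2\in\Gamma$ with attracting points in $U^+$ and repelling points in $U'^-$. Choose them so that $g$ does not send the attracting point of $g_2$ to the repelling point of $g_1$. By Lemma 2.1, the elements $g_1^i$, $g_2^i$ and $g_1^igg_2^i$ lie in $\mathcal S$ for large $i$.

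(4) Let $\mathcal V$ be a compact neighbourhood of $e^-$ in $\mathbb H\cup\partial\mathbb H$ with $\mathcal V\cap\partial\mathbb H\subset U'^-$. It is disjoint from $B^+$. Finitely many translates $g\mathcal V$, $g\in\mathcal G$, cover a neighbourhood of $\Lambda$. So for all but finitely many $\gamma$, some $h\in\gamma\mathcal G$ has $h^{-1}o\in\mathcal V$.

Rays from $\mathcal V$ to $B^+$ pass within bounded distance of $o$. Hence $hB^+\subset O_R(\gamma)\subset U^+$. Lemma 2.1, applied to convergent subsequences, gives $\bar n(h)\in U'$ and $\lambda(h)\ge\lambda_*$ with finitely many exceptions. ∎

## 3. A random walk with an exponential moment

We assume SPR in §§3–6. Fix a smooth $\phi\ge0$ on $\partial\mathbb H$ with $\{\phi>0\}=U^+$ and $\nu(\phi)=1$.

**Proposition 3.1.** *There is a probability measure $\mu$ with support $\mathcal S$ such that $\sum\mu(\gamma)\gamma_*(\phi\nu)=\phi\nu$ and $\sum\mu(\gamma)e^{\eta_0\lambda(\gamma)}<\infty$ for some $\eta_0>0$.*

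*Proof.* Fix $R$ large. For $\gamma\in\mathcal S$, put $\phi_\gamma=j_\gamma\cdot(\phi\circ\gamma^{-1})$, the density of $p(\gamma)\gamma_*(\phi\nu)$. It is supported in $\gamma B^+\subset O_R(\gamma)$. By (G1) and (G2), on all of $\partial\mathbb H$,
$$\phi_\gamma\le C,\qquad|\phi_\gamma(\xi)-\phi_\gamma(\xi')|\le C\big(e^{|\gamma|}d_o(\xi,\xi')\big)^a .$$

**Construction.** Let $\mathcal S(k)=\mathcal S\cap\Gamma(k)$. For a small $\kappa>0$, set $f_0=\phi$ and
$$f_{k+1}=f_k-\kappa\sum_{\gamma\in\mathcal S(k)}i_\gamma\phi_\gamma,\qquad i_\gamma=\min_{\gamma B^+}f_k,\qquad\mu(\gamma)=\kappa\, i_\gamma\, p(\gamma).$$
Bounded overlap gives $e^{-a/2}f_k\le f_{k+1}\le f_k$ when $\kappa$ is small. In particular $\mu>0$ on $\mathcal S$. With $q_k=\mu(\mathcal S(k))$,
$$\nu(f_n)=1-\sum_{k<n}q_k\ge\sum_{k\ge n}q_k .$$

**Regularity.** Let $\gamma\in\Gamma(n)$ and $\xi,\xi'\in O_R(\gamma)$. At stage $k$, boundedly many terms are nonzero at $\xi$ or $\xi'$. Their coefficients are at most $\kappa\max(f_k(\xi),f_k(\xi'))$. Hence
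$$|f_n(\xi)-f_n(\xi')|\le Ce^{-n}+C\kappa\sum_{k<n}e^{-a(n-k)}e^{a(n-k)/2}\max(f_n(\xi),f_n(\xi')),$$
with $C$ independent of $\kappa$. Fix $\kappa$ so small that this gives
$$\sup_{O_R(\gamma)}f_n\le2\inf_{O_R(\gamma)}f_n+Ce^{-n}.$$
The infimum vanishes unless $O_R(\gamma)\subset U^+$. In that case, with finitely many exceptions, Lemma 2.2(4) gives $h\in\gamma\mathcal G\cap\mathcal S$ with $p(\gamma)\inf_{O_R(\gamma)}f_n\le C\mu(h)$. Therefore
$$b_n:=\sum_{\gamma\in\Gamma(n)}p(\gamma)\sup_{O_R(\gamma)}f_n\le C\sum_{|j-n|\le C}q_j+Ce^{-n}.\tag{3.1}$$

**Excursions.** By (G3) and (G4), for $\nu$-almost every $\xi$ the ray $[o,\xi)$ visits $\Gamma\bar B(o,R)$ at arbitrarily large times. Consider its last visit at a time $\le n$ and its first visit at a time $\ge n$. They give $\gamma\in\Gamma$ and $h\in\Gamma_R$ with
$$\xi\in O_R(\gamma)\cap O_R(\gamma h),\qquad|\gamma|\le n+R,\qquad|h|\ge n-|\gamma|-R.$$
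For such a pair, $\nu(O_R(\gamma h))\le Cp(\gamma)p(h)$ by (G2). Summing over $h$ with SPR, we get, for some $\eta\in(0,1)$,
$$\nu(f_n)\le C\sum_{k\le n+R}e^{-\eta(n-k)}b_k.$$
By (3.1),
$$\sum_{j\ge n}q_j\le\nu(f_n)\le C\sum_je^{-\eta|n-j|}q_j+Ce^{-\eta n}.\tag{3.2}$$
The right side tends to $0$. So $\mu$ is a probability measure and $\phi\nu$ is stationary.

**Exponential moment.** Multiply (3.2) by $W_n=\min(e^{\eta_0n},W)$, where $\eta_0\le\eta/2$ and $W\geq1$, and sum over $n$:
$$\sum_jq_j\sum_{n\le j}W_n\le C_1\sum_jq_jW_j+C_1 .$$
Here $C_1$ is independent of $\eta_0$ and $W$. Take an integer $j_0\ge3(C_1+1)$ and $\eta_0\le1/j_0$. Then $\sum_{n\le j}W_n\ge(C_1+1)W_j$ for $j\ge j_0$. Hence $\sum_{j\ge j_0}q_jW_j\le4C_1$. Let $W\to\infty$. ∎

Let $\nu_0$ be $\phi\nu$, viewed on $B$. By contraction, it is the law of $\lim\gamma_1\cdots\gamma_n\cdot e$ for independent letters with law $\mu$. Its support contains $\Lambda^+$.

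For a word $w$, let $\mu(w)$ be the product of the masses of its letters. Sums over $w$ run over all words, including the empty one. By (2.3), for every interval $I$,
$$\sum_{w:\,\lambda(w)\in I}\mu(w)\le|I|+1.\tag{3.3}$$

## 4. Cancellation, uniformly in the twist

For $z\in\mathbb C$ and $\sigma\in\widehat M$, let $\tau_{z,\sigma}=e^{z\lambda}\otimes\sigma$, a representation of $L$ on $\mathcal H_\sigma$. Let $\rho$ be any unitary representation of $\Gamma$. For $F\in C^1(B,\mathcal H_\sigma\otimes\mathcal H_\rho)$, put
$$F_\gamma(x)=\big(\tau_{z,\sigma}(\ell(\gamma x))\otimes\rho(\gamma)\big)^{-1}F(\gamma\cdot x),\qquad\mathcal L_{z,\sigma}F=\sum_\gamma\mu(\gamma)F_\gamma .$$
On scalar functions let $\mathcal Pu(x)=\sum\mu(\gamma)u(\gamma\cdot x)$. Then $\nu_0(\mathcal Pu)=\nu_0(u)$.

In this section $z=ib$ is imaginary, and we write $\tau$ and $\mathcal L$. Let $|\tau|^2$ be the Casimir eigenvalue, so that $\sum_i|d\tau(Z_i)v|^2=|\tau|^2|v|^2$ for an orthonormal basis $(Z_i)$ of $\mathfrak g_0$. Put
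$$T=1+|\tau|,\qquad[F]=\max\big(|F|,T^{-1}\|dF\|\big),\qquad\|F\|_T=\sup_B[F].$$

**Proposition 4.1.** *For each $b_0>0$ there are $C,c>0$ such that $\|\mathcal L^n\|_T\le CTe^{-cn}$ for all $n$, all $\rho$, and all $\tau$ with $|\tau|\ge b_0$.*

Define
$$F^*(x)=\max_{x'\in B}e^{-T|x-x'|}[F](x'),\qquad V=\big(\mathcal P(F^{*2})\big)^{1/2}.$$
For $F\neq0$, both $\log F^*$ and $\log V$ are $T$-Lipschitz.

**Lemma 4.2.** *$(\mathcal LF)^*\le\max(|\mathcal LF|,V/2)\le V$.*

*Proof.* The maps $x\mapsto\gamma\cdot x$ and $x\mapsto\ell(\gamma x)$ are $\frac14$-Lipschitz. So, with $u=T|x-x'|$,
$$T^{-1}\|d\mathcal LF(x')\|\le\tfrac12\mathcal PF^*(x')\le\tfrac12e^{u/4}V(x).$$
Integrating along $[x,x']$ gives $|\mathcal LF(x')|\le|\mathcal LF(x)|+\frac12(e^u-1)V(x)$. Multiply both bounds by $e^{-u}$. Finally, $|\mathcal LF|\le V$ by Cauchy–Schwarz. ∎

**Lemma 4.3.** *Given $b_0$, there are $\beta_0,p_0\in(0,1)$ such that for each $H>0$ there is $\kappa\in(0,\frac34]$ with the following property. If $|\tau|\ge b_0$ and $\beta:=Te^{-\lambda(w)}\in[e^{-H}\beta_0,\beta_0]$, then for all $\rho$ and $F$,*
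$$\nu_0\big\{x:\ |\mathcal LF(w\cdot x)|^2\le(1-\kappa)V(w\cdot x)^2\big\}\ge p_0 .$$

*Proof.* **Step 1: non-concentration.** The *width* of a bounded subset $\mathcal X$ of a Euclidean space is the least oscillation on $\mathcal X$ of a unit linear form. If the width is at least $c_0$, the closed convex hull of $\mathcal X-\mathcal X$ contains the ball of radius $c_0$.

Let $X(y,x)\in\mathfrak g_1$ and $Y(y,x)\in\mathfrak g_{-1}$ be the components of $n(yx)$ and $\bar n(yx)$. The map $x\mapsto n(yx)$ is the boundary action of $y$, so $X(y,\cdot)$ is a rational submersion. By symmetry, so is $Y(\cdot,x)$. By Lemma 2.2(1) and compactness, the sets $X(y,\Lambda^+)$ and $Y(\Lambda^-,x)$ have width at least some $2c_0>0$ for all $y\in B'$ and $x\in B$. Two consequences follow.

* There is $p_0>0$ such that $X(y,E)$ has width $\ge c_0$ whenever $\nu_0(E)>1-p_0$. Indeed, such an $E$ is as dense in $\operatorname{supp}\nu_0$ as we wish.
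* For each $\lambda_1$ there is a finite $\mathcal A\subset\mathcal S$, with $\lambda\ge\lambda_1$ on $\mathcal A$, such that $Y(\bar n(\mathcal A),x)$ has width $\ge c_0$ for all $x\in B$. This uses Lemma 2.2(2).

Put $x_0=n(w)$, $X_x=\mathrm{Ad}(\ell(w))X(\bar n(w),x)$ and $Y_\gamma=Y(\bar n(\gamma),x_0)$. For such $E$ and $\mathcal A$, bilinearity and (2.1) give, for every vector $v$,
$$\sup_{x,x'\in E;\ \gamma,\gamma'\in\mathcal A}\big|d\tau([Y_\gamma-Y_{\gamma'},X_x-X_{x'}])v\big|\ge c_1\beta|v|.\tag{4.1}$$
The constant $c_1>0$ depends on $b_0$ but not on $\lambda_1$. The constants below are independent of $\lambda_1$, $\beta_0$ and $H$.

**Step 2: near equality.** Suppose the conclusion fails. Then the set $E$ of $x$ with $|\mathcal LF|^2>(1-\kappa)V^2$ at $w\cdot x$ has measure greater than $1-p_0$. Normalize $V(x_0)=1$. For small $\beta_0$ we have $\frac12\le V\le2$ on $w\cdot B$.

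At every point $x'\in B$,
$$V^2-|\mathcal LF|^2=\sum_\gamma\mu(\gamma)\Big(F^*(\gamma\cdot x')^2-|F_\gamma|^2+|F_\gamma-\mathcal LF|^2\Big),$$
and $F^*(\gamma\cdot x')\ge|F_\gamma(x')|$. Choose $\kappa$ with $4\kappa\le(e^{-H}\beta_0)^4\min_{\mathcal A}\mu$. Then for $\gamma\in\mathcal A$ and $x\in E$,
$$|F_\gamma(w\cdot x)-\mathcal LF(w\cdot x)|\le\beta^2,\qquad F^*(\gamma w\cdot x)\le C.\tag{4.2}$$
The set $\gamma w\cdot B$ has diameter $O(e^{-\lambda_1}\beta/T)$. So $F^*\le C$ on its convex hull, and $F$ varies on it by $O(\beta e^{-\lambda_1})$.

**Step 3: expansion.** By (2.2), $w\cdot x=x_0\xi$ with $\log\xi=X_x+O(e^{-2\lambda(w)})$. Also $\ell(\gamma x_0\xi)=\ell(\gamma x_0)\ell(y\xi)$, where $y=\bar n(\bar n(\gamma)x_0)$. The $\mathfrak g_0$-component of $\mathrm{Ad}(y)X_x$ is $[Y_\gamma,X_x]$. Hence
$$\ell(y\xi)=\ell(y\xi y^{-1})=\exp\big([Y_\gamma,X_x]+O(e^{-2\lambda(w)})\big).$$
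Since $Te^{-2\lambda(w)}\le\beta^2$, we obtain, for $\gamma\in\mathcal A$,
$$F_\gamma(w\cdot x)=F_\gamma(x_0)-d\tau([Y_\gamma,X_x])F_\gamma(x_0)+O(\beta^2+\beta e^{-\lambda_1}).$$

Fix $x_1\in E$ and put $v=\mathcal LF(w\cdot x_1)$, so $|v|\ge\frac14$. The last formula and (4.2) give $F_\gamma(x_0)=v+O(\beta)$. Therefore, for $x\in E$ and $\gamma\in\mathcal A$,
$$\mathcal LF(w\cdot x)=F_\gamma(x_0)-d\tau([Y_\gamma,X_x])v+O(\beta^2+\beta e^{-\lambda_1}).$$
The left side does not depend on $\gamma$, and the first term on the right does not depend on $x$. Taking the double difference in $x$ and $\gamma$ bounds the left side of (4.1) by $C(\beta^2+\beta e^{-\lambda_1})$. This contradicts (4.1) once $\lambda_1$ is fixed large and $\beta_0$ small. ∎

*Proof of Proposition 4.1.* Let $\|F\|_T\le1$. Put $u_k=((\mathcal L^kF)^*)^2$ and $Q_k=\nu_0(u_k)$, and set $Q_k=1$ for $k<0$. By Lemma 4.2, $u_k\le\mathcal Pu_{k-1}\le1$.

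Let $s=\log(T/\beta_0)$. Sample $x=\lim\gamma_1\cdots\gamma_n\cdot e$, and let $w$ be the first prefix with $\lambda(w)\ge s$. Then $x=w\cdot x'$, where $x'$ has law $\nu_0$ and is independent of $w$. Call the sample *good* if $\lambda(w)\le s+H$, and *bad* otherwise.

The function $u_k$ varies by a bounded factor on $w\cdot B$. So Lemmas 4.2 and 4.3 give, for $k\ge1$,
$$\mathbb E[u_k(x);\text{good}]\le C_H\,\nu_0(\mathcal Pu_{k-1}-u_k)=C_H(Q_{k-1}-Q_k).$$

For a bad sample write $w=w'\gamma$. There is an integer $j\ge0$ with $\lambda(w')\in[s-j-1,s-j)$, and then $\lambda(\gamma)\ge H+j-1$. Given $w'$, the latter event has probability at most $Ce^{-\eta_0(H+j)}$.

For each word $w''$ of $j$ letters, $w''w'\cdot B$ has diameter $O(1/T)$. So for $j\le k$,
$$\sup_{w'\cdot B}u_k\le\sup_{w'\cdot B}\mathcal P^ju_{k-j}\le C\inf_{w'\cdot B}\mathcal P^ju_{k-j}.$$
A sequence has at most one prefix with $\lambda\in[s-j-1,s-j)$. Summing over such $w'$ with weights $\mu(w')$ therefore gives at most $CQ_{k-j}$. For $j>k$ the same bound follows from $u_k\le1$. Altogether,
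$$Q_k\le C_H(Q_{k-1}-Q_k)+Ce^{-\eta_0H}\sum_{j\ge0}e^{-\eta_0j}Q_{k-j},$$
with $C$ independent of $H$.

Fix $H$ with $Ce^{-\eta_0H}\sum_je^{-\eta_0j/2}\le\frac12$. Then fix $c\in(0,\eta_0/2]$ with $C_He^c+\frac12<1+C_H$. For $S=\max_{i\le k}e^{ci}Q_i$ we get
$$(1+C_H)e^{ck}Q_k\le(C_He^c+\tfrac12)S.$$
So the maximum is not attained at $i=k\geq1$. By induction, $Q_k\le e^{-ck}$.

Finally, $u_k$ is $2T$-Lipschitz, so $u_{2k+1},u_{2k}\le\sup\mathcal P^ku_k\le Q_k+CT4^{-k}$. ∎

## 5. The renewal theorem

**Proposition 5.1.** *Let $\varphi:L\to\mathcal H_\rho$ be $\alpha$-Hölder, with compact support in $\{\lambda\ge t\}$, where $t\in\mathbb R$. Assume one of the following:*

* *(a) $\rho$ is the trivial representation on $\mathbb C$;*
* *(b) $\rho$ has gap $(\Sigma,\kappa)$;*
* *(c) $\varphi$ has mean zero on every coset of $M$.*

*Put $\bar r=\sum\mu(\gamma)\int\lambda(\gamma x)\,d\nu_0(x)$. For all small $\eta>0$, uniformly in $x\in B$ and $y\in B'$,*
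$$\sum_w\mu(w)\rho(w)^{-1}\varphi(\ell(ywx))=\frac{\mathbf 1_{(a)}}{\bar r}\int_L\varphi\,dl+O\big(e^{-\eta t}\|\varphi\|_\alpha\big).$$
*The constants depend on $\rho$ only through $(\Sigma,\kappa)$, and only in case (b).*

*Proof.* **Near the trivial frequency.** The operator $\mathcal L_{0,1}$ preserves constant functions and contracts derivatives by $\frac14$. On constants it acts as $\rho_\mu=\sum\mu(\gamma)\rho(\gamma)^{-1}$.

In case (b), Lemma 2.2(3) gives
$$\mathrm{Re}\langle v-\rho_\mu v,v\rangle=\tfrac12\sum\mu(\gamma)|\rho(\gamma)v-v|^2\ge c|v|^2.$$
So $I-\mathcal L_{0,1}$ is invertible with a uniform bound. By the exponential moment, $\mathcal L_{z,\sigma}$ is holomorphic in $z$ for $\mathrm{Re}\,z>-\eta_0$. Hence $(I-\mathcal L_{z,1})^{-1}$ is uniformly bounded on a fixed disc about $0$.

In case (a), $1$ is a simple isolated eigenvalue of $\mathcal L_{0,1}$, with projection $F\mapsto\nu_0(F)$. It perturbs to $1-\bar rz+O(z^2)$. So $(I-\mathcal L_{z,1})^{-1}$ has a simple pole at $0$, with residue $F\mapsto\nu_0(F)/\bar r$.

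**Other frequencies.** Since $M$ is connected, all remaining $\tau_{ib,\sigma}$ satisfy $|\tau|\ge2b_0$ for some $b_0>0$. On a disc of fixed small radius about $ib$, the function $\log\|\mathcal L_{z,\sigma}^n\|_T$ is subharmonic and at most $Cn$. On the vertical diameter it is at most $\log(CT)-cn$, by Proposition 4.1. The two-constants theorem, applied to each half-disc, gives
$$\|\mathcal L_{z,\sigma}^n\|_T\le CTe^{-cn/2}\qquad(|z-ib|\le\eta)$$
for a uniform $\eta>0$. So $\|(I-\mathcal L_{z,\sigma})^{-1}\|_T\le CT$ there.

**Inversion.** First let $\varphi$ be smooth and supported in $\{|\lambda-t|\le2\}$. Put
$$\hat\varphi(z,\sigma)=\int_L\tau_{z,\sigma}(l)\otimes\varphi(l)\,dl,\qquad F_{z,\sigma}(x')=\tau_{z,\sigma}(\ell(yx'))^{-1}\hat\varphi(z,\sigma).$$
We have $\ell(ywx)=\ell(y\,n(wx))\,\ell(wx)$. By Fourier inversion on $L$, the sum in the proposition equals
$$\sum_{\sigma\in\widehat M}\frac{\dim\sigma}{2\pi i}\int_{\mathrm{Re}\,z=\eta}\mathrm{tr}\,\big[(I-\mathcal L_{z,\sigma})^{-1}F_{z,\sigma}\big](x)\,dz .$$
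Here the operator acts column by column, and the trace is over $\mathcal H_\sigma$. In case (c) the term $\sigma=1$ vanishes.

The transform $\hat\varphi$ decays faster than any power of $T$, and all other factors grow polynomially. Move the contour to $\mathrm{Re}\,z=-\eta$. The residue in case (a) is the main term. The remaining integrals contribute $O(e^{-\eta t}\|\varphi\|_{C^q})$ for a fixed $q$.

By (3.3), both the sum and the main term are $O(\|\varphi\|_\infty)$. Mollifying at scale $e^{-\epsilon t}$ for $t\ge0$ therefore gives the Hölder statement, with a smaller $\eta$. A partition of unity in $\lambda$ handles general supports. ∎

## 6. Proof of Theorem B and of (1)⇒(2) in Theorem A

### The suspension

Let $\omega=(\gamma_i)_{i\in\mathbb Z}$ be independent letters with law $\mu$, and let $\theta$ be the shift. Put
$$x_\omega=\lim_k n(\gamma_1\cdots\gamma_k),\qquad y_\omega=\lim_k\bar n(\gamma_{-k}\cdots\gamma_0),\qquad g_\omega=x_\omega\,\bar n(y_\omega x_\omega)^{-1}.$$
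Then $g_\omega^+=x_\omega^+$ and $g_\omega^-=(y_\omega^{-1})^-$. Let $w_n=\gamma_1\cdots\gamma_n$ and $c_n(\omega)=\ell(w_nx_{\theta^n\omega})$. Comparing endpoints, and then $L$-components, gives
$$w_n\,g_{\theta^n\omega}=g_\omega\,c_n(\omega).\tag{6.1}$$
Extend $w_n$ and $c_n$ to $n<0$ as cocycles. The roof $r(\omega)=\lambda(c_1(\omega))\ge1$ has mean $\bar r$ and an exponential moment.

Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put
$$\chi_\omega(l)=\chi(\lambda(l))-\chi(\lambda(l)-r(\omega)),\qquad f_\omega(l)=\chi_\omega(l)f(g_\omega l).$$
Then $\sum_{n\in\mathbb Z}\chi_{\theta^n\omega}(c_n(\omega)^{-1}l)=1$. Define an $M$-invariant probability measure on $\Gamma\backslash G$ by $m'(f)=\bar r^{-1}\,\mathbb E\int_Lf_\omega\,dl$. Inserting the partition of unity and using (6.1), we get for equivariant $f,h$
$$\int\langle f(ga_t),h(g)\rangle\,dm'=\frac1{\bar r}\sum_{n\in\mathbb Z}\mathbb E\int_L\big\langle f_{\theta^n\omega}(l),\ \rho(w_n)^{-1}h_\omega(c_n(\omega)la_{-t})\big\rangle\,dl.\tag{6.2}$$

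Take $\rho$ trivial and $h=1$, and replace $\omega$ by $\theta^{-n}\omega$ in the $n$-th term. This shows that $m'$ is flow invariant.

In fact $m'=m$. Let $f$ be continuous, compactly supported and $M$-invariant. Whether its forward ergodic averages at $g$ tend to $m(f)$ depends only on $g^+$. By (G3) they do so for $\nu$-almost every $g^+$. Since $g_\omega^+$ has law $\phi\nu$, they do so $m'$-almost everywhere. Invariance of $m'$ gives $m'(f)=m(f)$.

### Decoupling

Let $\|f\|_\alpha,\|h\|_\alpha\le1$ and $k\ge1$. If $\omega$ and $\tilde\omega$ agree at the indices $-k<i\le k$, then
$$\|f_\omega-f_{\tilde\omega}\|_\infty+\|h_\omega-h_{\tilde\omega}\|_\infty\le Ce^{-\alpha k}.\tag{6.3}$$
Indeed, by (2.2), each of $g_\omega$, $g_{\theta\omega}$ and $c_1(\omega)$ changes by $O(e^{-k})$. So $a_{-u}g_\omega^{-1}g_{\tilde\omega}a_u$ is $O(e^{-k})$-close to $e$ for $u=0$ and, by (6.1), for $u=r(\omega)$. The sizes of its Bruhat components are monotone in $u$. So the same bound holds for $0\le u\le r(\omega)+3$, which gives (6.3).

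The terms $n<2k$ in (6.2) vanish unless $\lambda(c_{2k}(\omega))\ge t-1$. By the exponential moment they contribute $O(C_1^ke^{-\eta t})$, for a constant $C_1$ and small $\eta$.

For $n\ge2k$, take independent sequences $\omega=(\gamma_i)$ and $\omega'=(\gamma_i')$, and an independent word $w$ of $n-2k$ letters. Evaluate the $n$-th term on the concatenation $(\gamma_i)_{i\le k}\,w\,(\gamma'_i)_{i>-k}$, which has the correct law. Put $u=\gamma_1\cdots\gamma_k$, $v=\gamma'_{1-k}\cdots\gamma'_0$ and $x'=x_{\omega'}$. For this sequence, $w_n=uwv$ and
$$c_n=\ell(u)\ \ell\big(\bar n(u)\,w\,n(vx')\big)\ \ell(vx').$$

Replace the two functions in (6.2) by $f_{\omega'}$ and $h_\omega$. By (6.3), the integrand changes by $O(e^{-\alpha k})$. It changes only when $0\le\lambda(l)\le r(\omega')+3$ and, given $l$, when $\lambda(w)$ lies in an interval of length $r(\omega)+O(1)$. By (3.3), the total error over all $n\ge2k$ is $O(e^{-\alpha k})$.

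What remains is
$$\frac1{\bar r}\,\mathbb E\int_L\Big\langle\rho(v)f_{\omega'}(l),\ \sum_w\mu(w)\rho(w)^{-1}\varphi\big(\ell(\bar n(u)\,w\,n(vx'))\big)\Big\rangle\,dl,$$
where
$$\varphi(l')=\rho(u)^{-1}h_\omega\big(\ell(u)\,l'\,\ell(vx')\,l\,a_{-t}\big).$$
We have $\|\varphi\|_\alpha\le C$. For $l\in\operatorname{supp}f_{\omega'}$, the function $\varphi$ is supported where
$$\lambda(l')\ge t-\lambda(u)-\lambda(vx')-r(\omega')-1.$$
If $h$ has mean zero on $M$-orbits, then $\varphi$ satisfies (c).

Apply Proposition 5.1. In case (a), the main term integrates to $m(f)\overline{m(h)}$. In all cases the error integrates to $O(C_1^ke^{-\eta t})$. The total error is thus $O(e^{-\alpha k}+C_1^ke^{-\eta t})$. Take $k=1+\lfloor\epsilon t\rfloor$ with $\epsilon$ small. ∎

## 7. Exponential mixing implies SPR

The implication (2)⇒(3) in Theorem A is trivial. Assume (3). By mollification, (1.1) holds for $M$-invariant Hölder functions with a fixed compact support, with a smaller $\eta\le1$.

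Take a relatively compact open box $I^-\times I^+\times I$ in Hopf coordinates that meets the support of $m$. Let $f_0\ge0$ be smooth and supported in it, and put $f=\sum_\gamma f_0\circ\gamma$. Choose $f_0$ so that $f\le1$ and $m(f)>0$. For $0<\epsilon\le\eta/2$, put
$$W_s(v)=\exp\Big(-\epsilon\int_{-s}^0f(va_u)\,du\Big),\qquad Z(s)=m(W_s),\qquad\Phi_t=f\circ a_t-m(f).$$
We claim that, uniformly in $s,t\ge0$ and $\epsilon$,
$$|m(W_s\,f\,\Phi_t)|\le Ce^{-\eta t}Z(s).\tag{7.1}$$

Fix $\zeta\in I^-$. The vectors $(\zeta,\xi^+,u)$ are exponentially asymptotic in the past, up to a time shift. So $\log W_s(\zeta,\cdot,\cdot)$ is uniformly Lipschitz on $I^+\times I$. Let $w(\zeta)$ be the infimum of $W_s(\zeta,\cdot,\cdot)$ there. Then $H_\zeta=(W_sf_0J)(\zeta,\cdot,\cdot)$ has Hölder norm at most $Cw(\zeta)$.

Fix a smooth $\psi\ge0$ supported in $I^-$ with $\nu^-(\psi)=1$, and put $h_\zeta=\psi(\xi^-)H_\zeta(\xi^+,u)/J(\xi^-,\xi^+)$. Varying $\xi^-$ in $I^-$ changes $\Phi_t$ by $O(e^{-t})$. So exponential mixing gives
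$$\int H_\zeta\,\Phi_t(\zeta,\cdot,\cdot)\,d\nu\,du=\int h_\zeta\,\Phi_t\,dm+O(e^{-t}w(\zeta))=O(e^{-\eta t}w(\zeta)).$$
Integrate in $\zeta$ and use $\int_{I^-}w\,d\nu^-\le CZ(s)$. This proves (7.1).

Now let $E_t=W_t\circ a_t$. It satisfies $E_t=1-\epsilon\int_0^tE_s\,(f\circ a_s)\,ds$. Hence
$$-Z'(t)=\epsilon\,m(f)Z(t)+\epsilon\,m(E_t\Phi_t)=\epsilon\,m(f)Z(t)-\epsilon^2\int_0^tm(W_s\,f\,\Phi_{t-s})\,ds .$$
Since $Z(s)\le e^{\epsilon(t-s)}Z(t)$, (7.1) gives $-Z'\ge(\epsilon\,m(f)-C\epsilon^2)Z$. For small $\epsilon$ it follows that $Z(t)\le e^{-ct}$.

Finally, $E_t=1$ on the vectors that avoid $\operatorname{supp}f$ during $[0,t]$. These therefore have measure at most $e^{-ct}$, and (G4) gives SPR. This completes the proof of Theorem A. ∎

## 8. Haar measure and the spectral gap

From now on $\Psi=-\delta$. Let $\nu_K$ be the $K$-invariant probability measure on $\partial\mathbb H$, and put $b^\pm(g)=\lim_{t\to\infty}(|ga_{\pm t}|-t)$. Let $dl$ denote Haar measure on the fibres $gL$ of $g\mapsto(g^-,g^+)$. Consider the measures
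$$e^{s_+b^+(g)+s_-b^-(g)}\,d\nu_+(g^+)\,d\nu_-(g^-)\,dl,\qquad(\nu_\pm,s_\pm)\in\{(\nu,\delta),(\nu_K,D)\}.$$
The choice $\nu_\pm=\nu$ gives a multiple of $m$, and $\nu_\pm=\nu_K$ gives Haar measure. The mixed choices give the Burger–Roblin measures $m^+$ (with $\nu_+=\nu_K$) and $m^-$. All four descend to $\Gamma\backslash G$.

For $f\in C_c^\infty(G,\mathcal H_\rho)$, put $f^\Gamma=\sum_\gamma\rho(\gamma)f(\gamma^{-1}\cdot)\in\mathrm{Ind}_\Gamma^G\rho$. The next result is an effective form of Roblin's transversal argument [Ro].

**Proposition 8.1.** *Assume $\delta_\infty<\delta$. For trivial $\rho$ and $t\ge0$,*
$$e^{(D-\delta)t}\langle a_tf^\Gamma,h^\Gamma\rangle=c\,m^+(f)\overline{m^-(h)}+O\big(e^{-\eta t}\|f\|_{C^1}\|h\|_{C^1}\big),$$
*with $c>0$. If $\rho$ has gap $(\Sigma,\kappa)$, the same holds without the main term, uniformly in $\rho$. The implied constant depends on the supports, but $\eta$ does not.*

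*Proof.* Let $(\nu',s)$ be $(\nu,\delta)$ or $(\nu_K,D)$. Define
$$\mathcal R^+_{\nu'}f(gN)=\int_{g'\in gN}f(g')\,e^{sb^+(g')}\,d\nu'(g'^+).$$
Define $\mathcal R^-_{\nu'}h(g\bar N)$ in the same way, using $b^-$ and $g'^-$. These functions are smooth and compactly supported, because $g\mapsto(gN,g^+)$ is an open embedding.

The correlation for the measure with $\nu_\pm=\nu'$ unfolds as $\sum_\gamma I_\gamma$. Here $I_\gamma$ is the integral over $g\in G$ of $\langle\rho(\gamma)f(g'),h(g)\rangle$, with $g'=\gamma^{-1}ga_t$. Only $\gamma$ with $r:=|\gamma|=t+O(1)$ contribute, and there are $O(e^{\delta t})$ of them. By conformality, the measure equals
$$e^{-st}e^{sb^+(g')+sb^-(g)}\,d\nu'(g'^+)\,d\nu'(g^-)\,dl .$$

Write $\gamma=k_1a_rk_2^{-1}$ with $k_i\in K$, and let $t$ be large. If $g$ and $g'$ are bounded, then $g^+$ is close to $k_1^+$, so $g^-$ is not. Thus $g=k_1\bar n\,l\,n$ with bounded factors, and
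$$g'=k_2\,(a_{-r}\bar na_r)\,la_{t-r}\,(a_{-t}na_t).$$
Hence $a_{-r}\bar na_r$ and $n$ are $O(e^{-t})$. So $g$ is $O(e^{-t})$-close to the point of $k_1l\bar N$ with backward endpoint $g^-$. Likewise $g'$ is $O(e^{-t})$-close to the point of $k_2la_{t-r}N$ with forward endpoint $g'^+$. The same estimates hold whenever these two comparison points are bounded. Integrating in the coordinates $(g^-,g'^+,l)$ gives
$$e^{st}I_\gamma=\int_L\big\langle\rho(\gamma)\mathcal R^+_{\nu'}f(k_2la_{t-r}N),\ \mathcal R^-_{\nu'}h(k_1l\bar N)\big\rangle\,dl+O\big(e^{-t}\|f\|_{C^1}\|h\|_{C^1}\big).\tag{8.1}$$

Choose $\psi\in C_c^\infty(G)$ with $\mathcal R_\nu^+\psi>0$ on the support of $\mathcal R^+_{\nu_K}f$. Put $f_1=\psi\cdot\mathcal R^+_{\nu_K}f/\mathcal R_\nu^+\psi$. Then $\mathcal R_\nu^+f_1=\mathcal R^+_{\nu_K}f$, so the unnormalized BMS integral of $f_1$ is $m^+(f)$. Define $h_1$ symmetrically.

By (8.1), $e^{(D-\delta)t}\langle a_tf^\Gamma,h^\Gamma\rangle$ differs from the unnormalized BMS correlation of $f_1^\Gamma$ and $h_1^\Gamma$ by $O(e^{-t}\|f\|_{C^1}\|h\|_{C^1})$. Apply Theorems A and B. ∎

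The next lemma follows the argument of Cowling–Haagerup–Howe [CHH].

**Lemma 8.2.** *If $\pi$ is generated by vectors $v$ with $|\langle\pi(g)v,v\rangle|\le C_v\Xi_s(g)$, then $\pi$ has exponent $\le s$.*

*Proof.* Write $P_1\pi(g)P_2=\pi(\beta)$. The measure $|\beta|$ is at most $(d_1d_2)^2$ times the bi-$K$-invariant probability measure on $KgK$. Integration against $\Xi_s$ is multiplicative on bi-$K$-invariant measures. Hence
$$\langle\pi(\beta^**\beta)^nv,v\rangle\le C_v\,\Theta^{2n},\qquad\Theta=(d_1d_2)^2\,\Xi_s(g).$$
So $v$ lies in the spectral subspace of $\pi(\beta)^*\pi(\beta)$ for $[0,\Theta^2]$. The translates of $v$ satisfy the same hypothesis, so this subspace is the whole space. ∎

### Proof of Theorem C

**(2)⇒(3).** Fix $s\in(D/2,\delta)$ with $s\ge\delta-\eta$. Let
$$\mathcal D=\{f\in C_c^\infty(\Gamma\backslash G):\ m^+(kf)=0\text{ for all }k\in K\},$$
and let $\pi'$ be the subrepresentation it generates. By Proposition 8.1 and Lemma 8.2, $\pi'$ has exponent $\le s$. The same argument proves the last assertion of the theorem.

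The set $\mathcal D$ contains a hyperplane of $C_c^\infty(\Gamma\backslash G)^K$. So $\pi'^\perp$ has at most one line of $K$-fixed vectors. Take a $K$-invariant $h\in C_c^\infty(\Gamma\backslash G)$ with $m^\pm(h)>0$, and write $h=h_0+h_1$ with $h_1\in\pi'$ and $h_0\perp\pi'$. Proposition 8.1 gives $\langle a_th_0,h_0\rangle\sim c\,e^{-(D-\delta)t}$ with $c>0$. So $h_0$ spans that line and generates an irreducible representation $\pi_\delta$, whose spherical function must be $\Xi_\delta$.

Let $f\in C_c^\infty(\Gamma\backslash G)$ be $K$-finite and orthogonal to $\pi_\delta$. Then
$$\langle a_tkf,h\rangle=\langle a_tkf,h_1\rangle=O(e^{-(D-s)t}).$$
By Proposition 8.1, $f\in\mathcal D$. Such $f$ are dense in $\pi_\delta^\perp$, because each $K$-isotypic part of $\pi_\delta$ is finite dimensional. Thus $\pi_\delta^\perp=\pi'$.

**(3)⇒(1).** The spherical functions occurring in $\pi'$ are bounded by $\Xi_s$. So their Laplace eigenvalues are at least $s(D-s)>\delta(D-\delta)$.

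**(1)⇒(2).** This is clear if $\Gamma\backslash\mathbb H$ is compact, so assume it is not. The bottom $\lambda_0$ of the spectrum is a simple isolated eigenvalue.

The essential spectrum starts at or below $D^2/4$. To see this, take $u\in C_c^\infty(\mathbb H)$ with Rayleigh quotient close to $D^2/4$ and translate it far from $\Gamma o$. The function $(\sum_\gamma u^2\circ\gamma)^{1/2}$ has no larger Rayleigh quotient.

Hence $\lambda_0<D^2/4$. By the Elstrodt–Patterson–Sullivan–Corlette formula [Co], $\delta>D/2$ and $\lambda_0=\delta(D-\delta)$. The rest of the spectrum lies above $s(D-s)$ for some $s\in(D/2,\delta)$.

Let $A_r$ be the operator on $L^2(\Gamma\backslash\mathbb H)$ that integrates over balls of radius $r+2$ in $\mathbb H$. It is a rank one operator plus an operator of norm at most $\int_{B(o,r+2)}\Xi_s\le Ce^{sr}$. Let $\chi_R$ be the indicator of the complement of $\Gamma B(o,R-1)$. For $R$ large in terms of $r$, we get $\|\chi_RA_r\chi_R\|\le2Ce^{sr}$.

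Each $\gamma\in\Gamma_R$ with $|\gamma|>2R$ gives a segment from $\bar B(o,R)$ to $\bar B(\gamma o,R)$ at distance at least $R$ from $\Gamma o$. Let $N_n$ count the $\gamma$ for which its length lies in $((n-1)r,nr]$. Cut each such segment into $n$ equal parts, and place unit balls, of volume $v_1$, at the $n+1$ division points. With $\psi=\sum_\gamma\mathbf 1_{B(\gamma o,R+1)}$,
$$v_1^{n+1}N_n\le\langle(\chi_RA_r\chi_R)^n\psi,\psi\rangle\le\|\psi\|^2(2Ce^{sr})^n .$$
So $\Gamma_R$ has growth rate at most $s+r^{-1}\log(2C/v_1)$. This is less than $\delta$ for large $r$. ∎

### Proof of Corollary D

Let $f\ge0$ be a right $K$-invariant bump function on $G$, of integral one and supported in $\{|g|\le\epsilon\}$. The integral $\int_{|g|\le r}\langle gf^\Gamma,f^\Gamma\rangle\,dg$ lies between the orbit counts at radii $r-2\epsilon$ and $r+2\epsilon$.

The radial Haar density is $c\,e^{Dt}(1+O(e^{-2t}))$, and $m^\pm$ project to smooth positive densities on $\mathbb H$. By Proposition 8.1, the integral therefore equals
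$$c\,e^{\delta r}\big(1+O(\epsilon+\epsilon^{-C}e^{-\eta r})\big).$$
Take $\epsilon=e^{-\eta r/(C+1)}$. ∎
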